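\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand{\Div}{{\rm div}\,}

\begin{document}

\title[The exact range of $L_p$-estimates]
{The exact range of $L_p$-estimates for parabolic and elliptic
equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of $p$ in which the $L_p$-estimate of the
gradient holds for divergence form parabolic and elliptic equations
and systems of $q$-Laplace type with merely measurable coefficients.
The range is explicit, depends only on $q$ and the ellipticity ratio,
and is the same in all dimensions $d\geq2$. This gives the best
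exponent in the Meyers--Gehring theory of higher integrability.
For the $q$-Laplacian itself it gives the exact threshold in the
Iwaniec--Sbordone problem on estimates below the energy exponent.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to find out how much of the $L_p$-theory remains when
nothing but measurability is assumed about the coefficients. Krylov
\cite{Kr} proved solvability for all $p\in(1,\infty)$ if they are
measurable in $t$ and $VMO$ in $x$. Without the condition in $x$,
non-divergence equations may lose even weak uniqueness \cite{Na}.
For divergence form equations the estimate of the gradient survives
when $p$ is in some interval around the energy exponent. We determine
this interval, in every dimension, for linear equations and for
equations with any growth exponent $q\in(1,\infty)$.

The existence of such an interval was proved by Meyers \cite{Me} for
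linear elliptic equations. For nonlinear ones it was proved in
\cite{ME}, following Gehring \cite{Ge}, above the energy exponent and
in \cite{IS1}, \cite{Le} below it. The parabolic counterparts are in
\cite{KL1}, \cite{KL2}. These proofs do not identify the endpoints.
For linear elliptic equations in the {\em plane\/} the endpoints are
known thanks to Astala's theorem \cite{As} on quasiconformal mappings
(see \cite{LN}, \cite{AIS}, \cite{AFS}, \cite{NPP}), and Iwaniec and
Sbordone \cite{IS2} conjectured that they are the same in all
dimensions. Recent parabolic counterexamples can be found in
\cite{DL}.

For $q\ne2$ the problem is nontrivial even with constant coefficients.
Then all $p\geq q$ are allowed by a theorem of Iwaniec \cite{Iw2},
which was extended to $VMO$ coefficients and to parabolic systems in
\cite{KZ} and \cite{AM}. It was conjectured in \cite{IS1} that one can
go down to $\max(1,q-1)$. Colombo and Tione \cite{CT} disproved this
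(see also \cite{Sc}). We show that the exponent produced by their
construction is the true threshold. With measurable coefficients and
$q\ne2$ we know of no earlier determination of either endpoint, even
in the plane.

Our approach has two ingredients. The first is a truncation, with no
loss in constants, of a linear combination of the gradient and the
flux. It is a vector-valued form of partial balayage (see \cite{GS}).
The idea of using an obstacle problem in place of the
Calder\'on--Zygmund decomposition comes from the work of Ouyang,
Spector, and Stockdale \cite{OSS} on Riesz transforms. For $q=2$ one
truncation at each level is enough. Since this case is only a short
step away from \cite{OSS}, it may have been noticed independently, and
we claim no priority for it (see Remark \ref{rem:sverak}). For $q\ne2$
the gradient and the flux scale differently, and adding up the
inequalities from separate levels loses sharpness. The second
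ingredient is to truncate {\em repeatedly}, lowering the level and
changing the linear combination at each step. This leads to nonlinear
relatives of Burkholder's function \cite{Bu}.

The results are stated in Section \ref{sec:main}. Section
\ref{sec:aux} contains the truncation argument and a general criterion
for $L_p$-estimates. We apply the criterion in Section \ref{sec:pos}
and show in Section \ref{sec:neg} that the range it gives cannot be
enlarged.

\section{Main results}\label{sec:main}

Fix integers $d,m\geq1$ and numbers $q\in(1,\infty)$,
$0<\delta\leq K<\infty$. Set
$$
\kappa=K/\delta,\qquad r=\max(1,q-1).
$$
Let $E$ be the space of $m\times d$ matrices with the Euclidean scalar
product. The gradient $u_x$ of an $\bR^m$-valued function takes values
in $E$, and the divergence is taken row by row. We consider, in the
sense of distributions, the parabolic equation
\begin{equation}\label{par}
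u_t+\Div A(t,x,u_x)=\Div(|f|^{q-2}f)\quad\text{in }\bR^{d+1}
\end{equation}
and the elliptic equation
\begin{equation}\label{ell}
\Div A(x,u_x)=\Div(|f|^{q-2}f)\quad\text{in }\bR^{d}.
\end{equation}
The only assumption on the $E$-valued Borel function $A$ is that
\begin{equation}\label{str}
A(t,x,\xi)\cdot\xi\geq\delta|\xi|^q,\qquad
|A(t,x,\xi)|\leq K|\xi|^{q-1}.
\end{equation}
Accordingly, $L_p$ means $L_p(\bR^{d+1})$ or $L_p(\bR^d)$.

To describe the range of $p$, introduce
$$
\Theta(p)=\frac{(p-1)(p-q+1)}{p\,|p-q|},\qquad
\Gamma_\pm=\max_{y\in\bR}
\frac{\kappa\cosh((q-2)y)\pm1}{\cosh(qy)+1}.
$$
Since $(p-1)(p-q+1)=p(p-q)+q-1$, the function $\Theta$ increases from
$0$ to $\infty$ on $[r,q)$ and decreases from $\infty$ to $1$ on
$(q,\infty]$. Hence there are unique $p_-\in[r,q)$ and
$p_+\in(q,\infty]$ such that
$$
\Theta(p_-)=\Gamma_-,\qquad\Theta(p_+)=\Gamma_+.
$$

\begin{theorem}\label{thm:est}
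Let $p_-<s\leq p<p_+$ and $f\in L_s\cap L_p$. Let $u$ be a locally
integrable solution of \eqref{par} or \eqref{ell} with $u_x\in L_s$.
Then $u_x\in L_p$ and
\begin{equation}\label{est}
\|u_x\|_{L_p}\leq N\|f\|_{L_p},
\end{equation}
where $N=N(p,q,\delta,K)$ is independent of $d$ and $m$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $d\geq2$, $m=1$, and $p\in(r,\infty)\setminus(p_-,p_+)$. Then,
both for \eqref{par} and for \eqref{ell}, there is no $N$ such that
\eqref{est} holds for all $u\in C_0^\infty$ and all $A$ of the form
$|\xi|^{q-2}a(x)\xi$ satisfying \eqref{str}.
\end{theorem}

\begin{remark}
If $2\kappa(q-2)^2\leq(\kappa\pm1)q^2$, then comparing power series
shows that the maximum defining $\Gamma_\pm$ is attained at $y=0$,
so that
$$
p_\pm|p_\pm-q|=\frac{2(q-1)}{\kappa\mp1}.
$$
In particular, for $4-2\sqrt2\leq q\leq4+2\sqrt2$ and all $K>\delta$,
$$
p_+=\frac q2+\sqrt{\frac{q^2}4+\frac{2(q-1)\delta}{K-\delta}}\,.
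$$
\end{remark}

\begin{theorem}\label{thm:loc}
Let $p_-<s\leq p<p_+$. If $u\in W^1_{s,loc}$ satisfies \eqref{ell} in
a domain and $f\in L_{p,loc}$ there, then $u\in W^1_{p,loc}$ there.
\end{theorem}

\begin{remark}\label{rem:CT}
For $\kappa=1$ condition \eqref{str} means that
$A=\delta|\xi|^{q-2}\xi$. Then $p_+=\infty$ and, as we will see in
Section \ref{sec:neg},
\begin{equation}\label{CT}
p_-=\max_{b>0}\phi(b),\qquad
\phi(b)=\frac1{1+b}+\frac{(q-1)b^{q-1}}{1+b^{q-1}}.
\end{equation}
This is the exponent of the laminates in \cite{CT}. For instance,
$p_-\approx2.09$ if $q=3$. By Theorem \ref{thm:loc}, every very weak
$q$-harmonic function or mapping whose gradient is locally summable to
a power greater than \eqref{CT} has locally finite energy.
\end{remark}

Our last result says what becomes of Theorems 2.4 and 2.8 of \cite{Kr}
when the $VMO_x$ assumption is removed. Let $m=1$, $q=2$, and
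$$
\mathcal Lu=(a^{ij}u_{x^i}+\hat b^ju)_{x^j}+b^iu_{x^i}+b^0u,
$$
where the coefficients are bounded measurable functions of $(t,x)$ and
$a\xi\cdot\xi\geq\delta|\xi|^2$, $|a\xi|\leq K|\xi|$.

\begin{theorem}\label{thm:lin}
Let $p\in(1,\infty)$. Suppose that
$$
\frac{\kappa-1}{\kappa+1}<(p-1)^2<\frac{\kappa+1}{\kappa-1},
$$
or that $a$ is symmetric and $|1/p-1/2|<1/(2\sqrt\kappa)$.
Then for any $T\in(0,\infty)$ and $f,g\in L_p((0,T)\times\bR^d)$ the
problem
$$
u_t+\mathcal Lu=\Div f+g,\qquad u(T,\cdot)=0
$$
has a unique solution $u\in L_p((0,T),W^1_p)$ with
$u_t\in L_p((0,T),W^{-1}_p)$. If the coefficients are independent of
$t$ and $\lambda$ is large enough, then $\mathcal L-\lambda$ is an
isomorphism of $W^1_p$ onto $W^{-1}_p$.
\end{theorem}

\begin{remark}
The interval for symmetric $a$ is the one conjectured in \cite{IS2}.
It cannot be enlarged for $d\geq2$ by the planar examples in \cite{Me}
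and \cite{AFS}.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

We write points of $E\times E$ as $W=(X,Y)$. Later $X$ will be the
gradient and $Y$ the flux. For $E$-valued $w$ set $Gw=(\Div w)_x$.

Let $\bT$ be a torus $\bR^{d+1}/L\mathbb Z^{d+1}$ with Lebesgue measure
normalized to have mass one. Let $W^{1,2}_2$ be the space of
$E$-valued $w$ with $w,w_t,w_x,w_{xx}\in L_2(\bT)$. Denote by $\cP$
the linear space of all $W$ of the form
\begin{equation}\label{pot}
X=Gv,\qquad Y=-v_t+\Delta z-Gz
\end{equation}
with $v,z\in W^{1,2}_2$. Since $\Div(\Delta z-Gz)=0$, integration by
parts gives
\begin{equation}\label{null}
\int_\bT W=0,\qquad\int_\bT X\cdot Y=0\qquad\text{for }W\in\cP.
\end{equation}

\begin{lemma}\label{lem:cut}
Let $W\in\cP$, $\alpha,\beta,R>0$, and $Z=\alpha X+\beta Y$. Then there
are $W'=(X',Y')\in\cP$ and a measurable $\Omega\subset\bT$ such that

(i) $W'=W$ a.e. outside $\Omega$;

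(ii) $|\alpha X'+\beta Y'|\leq R$ a.e. in $\bT$;

(iii) $\int_\Omega|Z|\geq R|\Omega|$ and
$\int_\Omega X\cdot Y=\int_\Omega X'\cdot Y'$.
\end{lemma}

\begin{proof}
Set $Hw=\beta w_t-\alpha\Delta w$. If $\psi$ is a smooth convex
function on $E$ with bounded Hessian and $w\in W^{1,2}_2$, then
\begin{equation}\label{kato}
\int_\bT Hw\cdot\nabla\psi(w)
=\alpha\sum_i\int_\bT\nabla^2\psi(w)w_{x^i}\cdot w_{x^i}\geq0.
\end{equation}
Take
$\psi_\varepsilon(w)=R(|w|^2+\varepsilon^2)^{1/2}+\varepsilon|w|^2/2$.
Its Hessian lies between $\varepsilon$ and some
$\Lambda=\Lambda(\varepsilon)$. Since the norm of $(H+\Lambda)^{-1}$
in $L_2$ is $1/\Lambda$, the mapping
$$
w\mapsto(H+\Lambda)^{-1}(Z+\Lambda w-\nabla\psi_\varepsilon(w))
$$
is a contraction in $L_2$. Its fixed point
$w_\varepsilon\in W^{1,2}_2$ satisfies
$$
Hw_\varepsilon+\nabla\psi_\varepsilon(w_\varepsilon)=Z.
$$

Multiplying this equation by $Hw_\varepsilon$ and using \eqref{kato},
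we get $\|Hw_\varepsilon\|_{L_2}\leq\|Z\|_{L_2}$. By Parseval's
identity, $w_\varepsilon-\bar w_\varepsilon$ is bounded in
$W^{1,2}_2$, where the bar denotes the mean. Multiplying by
$w_\varepsilon$ and recalling that $\bar Z=0$, we get
$$
R\int_\bT(|w_\varepsilon|-\varepsilon)\leq
\int_\bT Z\cdot(w_\varepsilon-\bar w_\varepsilon).
$$
Thus the means are bounded as well. Along a sequence
$\varepsilon\to0$ we have $w_\varepsilon\to w$ weakly in $W^{1,2}_2$
and a.e. Let $\Omega=\{w\ne0\}$. In the limit
\begin{equation}\label{obst}
|Z-Hw|\leq R\ \text{ a.e.},\qquad
Z-Hw=Rw/|w|\ \text{ a.e. in }\Omega.
\end{equation}

Now define
$$
X'=X+Gw,\qquad Y'=Y-w_t+(\alpha/\beta)(\Delta w-Gw).
$$
Then $W'\in\cP$ and $\alpha X'+\beta Y'=Z-Hw$, which gives (ii). The
derivatives of a Sobolev function vanish a.e. on its zero set. Hence
$w_t$, $w_x$, and then $w_{xx}$ vanish a.e. outside $\Omega$, which
gives (i). The equality in (iii) follows from (i) and \eqref{null}.
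Finally, \eqref{kato} with $\psi=\psi_\varepsilon$ and
$\varepsilon\to0$ yields $\int_\Omega Hw\cdot w/|w|\geq0$. Therefore
$\int_\Omega Z\cdot w/|w|\geq R|\Omega|$ by \eqref{obst}.
\end{proof}

\begin{remark}\label{rem:sverak}
Here is what one truncation gives. Let $S(W)=4X\cdot Y$ if
$|X+Y|+|X-Y|\leq1$ and $S(W)=2|X+Y|-1$ otherwise. Then
$S\geq2|X+Y|-1$ everywhere and $S\geq4X\cdot Y$ if $|X+Y|\leq1$.
With $\alpha=\beta=R=1$ we obtain
$$
\int_\bT S(W)\geq\int_{\Omega^c}4X'\cdot Y'+|\Omega|
\geq\int_\bT4X'\cdot Y'=0.
$$
For time-independent fields in the plane this is the inequality
conjectured by \v Sver\'ak. As shown in \cite{BM}, it implies
Iwaniec's conjecture \cite{Iw1} on the norm of the Beurling transform.
We do not use these facts below.
\end{remark}

Next we prepare the iteration. Fix $p>r$, $p\ne q$, numbers
$\theta>1$, $M>0$, and an integer $n\geq1$. Let $\tau=\log\theta$,
$\sigma(s)=\tau/(1-\theta^{-s})$, and
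$$
\sigma_0=\sigma(p),\quad\sigma_1=\sigma(p-1),\quad
\sigma_2=\sigma(p-q+1),\quad\sigma_3=\sigma(p-q).
$$
Note that $\sigma_1,\sigma_2\geq\sigma_0\geq\tau$, that $\sigma_3$ has
the sign of $p-q$, and that $\sigma(s)\to1/s$ as $\theta\downarrow1$.
For $k=0,...,n$ introduce the levels $\rho_k=M\theta^{k-n}$. They
satisfy
\begin{equation}\label{diff}
\sigma(s)(\rho_k^s-\rho_{k-1}^s)=\tau\rho_k^s.
\end{equation}
Also set
\begin{gather*}
Z_k=\sigma_1\rho_k^{p-1}X+\sigma_2\rho_k^{p-q+1}Y,\qquad
R_k=(\sigma_1+\sigma_2)\rho_k^p,\\
\ell_k(W)=|Z_k|-\sigma_3\rho_k^{p-q}X\cdot Y-\sigma_0\rho_k^p,\\
h_k(W)=R_k-\sigma_3\rho_k^{p-q}X\cdot Y-\sigma_0\rho_k^p,\qquad
C_k=\{W:|Z_k|\leq R_k\}.
\end{gather*}

\begin{lemma}\label{lem:alg}
For $k\geq1$, on $C_k$ we have $\ell_{k-1}\leq h_k$,
$h_{k-1}\leq h_k$, and
\begin{equation}\label{prod}
X\cdot Y\leq\frac{(\sigma_1+\sigma_2)^2}{4\sigma_1\sigma_2}\rho_k^q.
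\end{equation}
\end{lemma}

\begin{proof}
By homogeneity we may take $\rho_k=1$. Estimate \eqref{prod} follows
from $4\xi\cdot\eta\leq|\xi+\eta|^2$. By \eqref{diff},
$$
h_k-h_{k-1}=\tau\Big(\frac{\sigma_1+\sigma_2}{\sigma_0}-1
-X\cdot Y\Big).
$$
This is nonnegative by \eqref{prod}, since
$$
\frac{(\sigma_1+\sigma_2)^2}{4\sigma_1\sigma_2}\leq
\frac{\sigma_1+\sigma_2}{2\sigma_0}\leq
\frac{\sigma_1+\sigma_2}{\sigma_0}-1.
$$

Next, take a unit $\omega\in E$ with $Z_{k-1}\cdot\omega=|Z_{k-1}|$.
Again by \eqref{diff},
$$
\ell_{k-1}-h_k=\tau(X-\omega)\cdot(Y-\omega)-(R_k-Z_k\cdot\omega).
$$
Since $\sigma_1(X-\omega)+\sigma_2(Y-\omega)=Z_k-R_k\omega$ and
$|Z_k|\leq R_k$,
$$
4\sigma_1\sigma_2(X-\omega)\cdot(Y-\omega)\leq|Z_k-R_k\omega|^2
\leq2R_k(R_k-Z_k\cdot\omega).
$$
Together with
$\tau R_k=\tau(\sigma_1+\sigma_2)\leq2\sigma_1\sigma_2$ this gives
$\ell_{k-1}\leq h_k$.
\end{proof}

Define $V_0=\ell_0$ and, for $k\geq1$,
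$$
V_k=\max(\ell_k,V_{k-1})\ \text{ on }C_k,\qquad
V_k=\ell_k\ \text{ outside }C_k.
$$
These functions grow at most quadratically.

\begin{lemma}\label{lem:iter}
For any $W\in\cP$ we have $\int_\bT V_n(W)\geq-\sigma_0\rho_0^p$.
\end{lemma}

\begin{proof}
First we check by induction that
\begin{equation}\label{Vh}
V_{k-1}\leq h_k\quad\text{on }C_k.
\end{equation}
If $k=1$ or $W\notin C_{k-1}$, then $V_{k-1}=\ell_{k-1}$. Otherwise
$V_{k-1}=\max(\ell_{k-1},V_{k-2})\leq h_{k-1}$. In both cases Lemma
\ref{lem:alg} gives \eqref{Vh}.

Now take $W\in\cP$ and apply Lemma \ref{lem:cut} with $Z=Z_k$ and
$R=R_k$. Then $W'\in C_k$ a.e. Outside $\Omega$ we have $W=W'$ and
hence $V_k(W)\geq V_{k-1}(W')$. By (iii) and \eqref{Vh},
$$
\int_\Omega V_k(W)\geq\int_\Omega\ell_k(W)\geq
\int_\Omega h_k(W')\geq\int_\Omega V_{k-1}(W').
$$
Thus the infimum of $\int_\bT V_k$ over $\cP$ does not decrease with
$k$. For $k=0$ it is at least $-\sigma_0\rho_0^p$ by \eqref{null}.
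\end{proof}

We now pass to the whole space. Set
$$
\lambda\circ W=(\lambda X,\lambda^{q-1}Y),\qquad
[W]=|X|+|Y|^{1/(q-1)},
$$
so that $[\lambda\circ W]=\lambda[W]$ and $|X\cdot Y|\leq[W]^q$.
We call a function $W$ a {\em pair\/} if $X=u_x$ for a locally
integrable $u$ and either $u_t+\Div Y=0$ in $\bR^{d+1}$ or, in the
elliptic case, $\Div Y=0$ in $\bR^d$.

\begin{lemma}\label{lem:dense}
Let $s>r$ and $s'=s/(q-1)$. Any pair with $[W]\in L_s$ is the limit in
$L_s\times L_{s'}$ of pairs \eqref{pot} with $v,z\in C_0^\infty$.
In the elliptic case $v$ and $z$ depend only on $x$.
\end{lemma}

\begin{proof}
We have $GX=\Delta X$ and $X_t+GY=0$. These relations are preserved by
Fourier multipliers. Since $s,s'\in(1,\infty)$, we may therefore
assume that the Fourier transform of $W$ is supported in a compact set
on which the spatial frequency does not vanish. Then $v=\Delta^{-1}X$
and $z=\Delta^{-1}Y$ are smooth and bounded, and they belong with all
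derivatives to $L_s$ and $L_{s'}$, respectively. Furthermore,
$v_t=-Gz\in L_{s'}$ and \eqref{pot} holds.

Multiply $v$ and $z$ by cut-off functions $\zeta(x/j)\eta(t/l)$, let
$l\to\infty$, and then let $j\to\infty$. The only term needing
attention is $l^{-1}\eta'(t/l)\zeta(x/j)v$. Its $L_{s'}$-norm is at
most $N(j)l^{-1+1/s'}$, which tends to zero. In the elliptic case we
omit $\eta$.
\end{proof}

Let $\cM\subset E\times E$ be a nonempty closed set, invariant under
$W\mapsto\lambda\circ W$ for $\lambda>0$, such that $X\cdot Y>0$ on
$\cM\setminus\{0\}$. The function
$$
D(W)=\min_{W'\in\cM}[W-W']
$$
is continuous, is homogeneous like $[W]$, and satisfies $D\leq[W]$.
We call $p>r$ {\em admissible\/} if $p=q$ or if there is a $c$ with
$c(p-q)>0$ such that
\begin{equation}\label{adm}
\Big|\frac X{p-1}+\frac Y{c(p-q+1)}\Big|<
\frac{X\cdot Y}{c(p-q)}+\frac1p\quad\text{for all }W\in\cM.
\end{equation}
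The following criterion is the goal of this section.

\begin{theorem}\label{thm:crit}
Let $p$ be admissible. There are constants $N$ and $\nu>0$ with the
following property. Let $W$ be a pair with $[W]\in L_s$, where
$s\in[q,p]$ if $p>q$ and $s\in[p-\nu,p]$ if $p\leq q$. Then
\begin{equation}\label{crit}
\int[W]^p\leq N\int D(W)^p.
\end{equation}
If $p<q$, the same $\nu$ can be used for all exponents close to $p$.
\end{theorem}

\begin{proof}
If $p=q$, put $c=-1$. Along with $W$, the function $(X,Y/c)(t/c,x)$ is
a pair. We make this substitution and change $\cM$ accordingly, which
alters $[W]$ and $D$ only by bounded factors. Thus, on
$\cM\setminus\{0\}$ the product $X\cdot Y$ is now positive if $p>q$
and negative if $p\leq q$, and for $p\ne q$ condition \eqref{adm}
holds with $c=1$. By compactness and homogeneity, for small
$\varepsilon>0$,
\begin{equation}\label{sign}
\pm X\cdot Y\geq\varepsilon[W]^q\quad\text{if }D(W)<\varepsilon[W],
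\end{equation}
where the sign is $+$ for $p>q$ and $-$ for $p\leq q$.

For $M>0$ and a small $\gamma\in(0,1)$ define
\begin{align*}
\Phi&=[W]^q\min([W],M)^{p-q},&
B&=\{D\geq\varepsilon[W]\}&&\text{if }p>q,\\
\Phi&=[W]^r\min([W],M)^{p-r},&
B&=\{D\geq\varepsilon[W]\}\cup\{[W]\geq\gamma M\}&&\text{if }p\leq q.
\end{align*}
We claim that, with $\varepsilon,\gamma,N$ independent of $M$ and of
the torus,
\begin{equation}\label{key}
\int\Phi(W)\leq N\int_{W\in B}\Phi(W)\qquad\text{for }W\in\cP.
\end{equation}

{\em Step 1. Proof of \eqref{key} for $p\ne q$.} The function
$$
\Big|\frac{\rho^{q-1}X}{p-1}+\frac{\rho Y}{p-q+1}\Big|
-\frac{X\cdot Y}{p-q}-\frac{\rho^q}p
$$
is negative on the compact set
$\{\rho\geq0,\ W\in\cM,\ \rho+[W]=1\}$. For $\rho>0$ this is
\eqref{adm} at $\rho^{-1}\circ W$, and for $\rho=0$ it follows from
the sign of $X\cdot Y$. Hence we can fix $\varepsilon$ small and
$\theta$ close to $1$ so that, for all $M,n,k$,
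\begin{equation}\label{neg}
\ell_k(W)\leq-\varepsilon\rho_k^{p-q}(\rho_k+[W])^q
\quad\text{if }D(W)<\varepsilon[W].
\end{equation}

Fix a point $W$. By construction $V_n(W)=\ell_k(W)$ for some $k$ such
that either $k=n$ or $W\in C_{k+1}$. Write $\rho=\rho_k\leq M$. By
\eqref{prod},
\begin{equation}\label{alt}
\rho=M\quad\text{or}\quad X\cdot Y\leq N\rho^q.
\end{equation}

If $p>q$, set $V=V_n$. Young's inequality gives
$$
V\leq\rho^{p-q}(N[W]^q-\sigma_0\rho^q/2)\leq N\Phi.
$$
Outside $B$ we have $\min([W],M)\leq N\rho$ by \eqref{sign} and
\eqref{alt}, and then $V\leq-\Phi/N$ by \eqref{neg}.

If $p<q$, set $V=V_n+\sigma_3M^{p-q}X\cdot Y$, so that
$$
V=(|Z_k|-\sigma_0\rho^p)+|\sigma_3|(\rho^{p-q}-M^{p-q})X\cdot Y.
$$
The first term is negative unless $\rho\leq N[W]$, in which case it is
at most $N\rho^{p-r}[W]^r\leq N\Phi$. By \eqref{alt} the second term
is at most
$$
N\rho^{p-q}\min(\rho,[W])^q\leq N\min(M,[W])^p\leq N\Phi.
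$$
Outside $B$ we have $\Phi=[W]^p$ and, by \eqref{neg},
$$
V\leq-\varepsilon[W]^p+|\sigma_3|M^{p-q}[W]^q\leq-\varepsilon\Phi/2
$$
if $\gamma$ is small.

In both cases $V\leq N\Phi$ everywhere and $V\leq-\Phi/N$ outside $B$.
Also $\int_\bT V(W)\geq-\sigma_0M^p\theta^{-np}$ for $W\in\cP$ by
\eqref{null} and Lemma \ref{lem:iter}. Letting $n\to\infty$ we obtain
\eqref{key}.

{\em Step 2. Proof of \eqref{key} for $p=q$.} Apply Lemma
\ref{lem:cut} with $Z=M^{q-1}X+MY$ and $R=2M^q$, and write $B$ also
for the set where $W\in B$. For small $\gamma$ we have $|Z|\leq M^q$
if $[W]<\gamma M$, and $|Z|\leq N\Phi$ otherwise. Hence (iii) gives
$$
M^q|\Omega|\leq N\int_B\Phi.
$$
By (ii), $X'\cdot Y'\leq M^q$ a.e. Therefore, by (i) and \eqref{sign},
$$
0=\int_\bT X'\cdot Y'\leq M^q|\Omega|+\int_B\Phi
-\varepsilon\int_{(B\cup\Omega)^c}\Phi.
$$
Since $\int_{\Omega\setminus B}\Phi\leq M^q|\Omega|$, we again get
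\eqref{key}.

{\em Step 3. Conclusion.} A pair \eqref{pot} with
$v,z\in C_0^\infty$ can be placed on a large torus (as a function
independent of $t$ in the elliptic case). So it satisfies \eqref{key}
with integration over the whole space. The function $\Phi$ is
continuous, $B$ is closed, and $\Phi\leq M^{p-s}[W]^s$, where we take
$\nu\leq(p-r)/2$. By Lemma \ref{lem:dense}, the pair in the theorem is
an a.e. limit of such pairs $W_j$ with $\sup_j[W_j]\in L_s$. By
Fatou's lemma it also satisfies \eqref{key}.

Observe that $\Phi\leq\varepsilon^{-p}D^p$ where
$D\geq\varepsilon[W]$. For $p>q$ we now get \eqref{crit} by letting
$M\to\infty$. For $p\leq q$ we have
\begin{equation}\label{geh}
\int_{[W]\leq M}[W]^p\leq N\int D^p
+NM^{p-r}\int_{[W]\geq\gamma M}[W]^r.
\end{equation}
If $s=p$, the last term tends to zero as $M\to\infty$. If
$\mu:=p-s>0$, we argue as in \cite{Ge} and \cite{Le}. Multiply
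\eqref{geh} by $\mu T^\mu M^{-1-\mu}$ and integrate over
$M\in(T,\infty)$. On the left we obtain
$$
I:=\int[W]^p\min(1,T/[W])^\mu\leq T^\mu\int[W]^s<\infty.
$$
Since $s-r\geq(p-r)/2$, the result is
$$
I\leq N\int D^p+N\mu T^\mu\int_{[W]\geq\gamma T}[W]^s
\leq N\int D^p+N_1\mu I,
$$
with $N_1$ independent of $\mu$ and $T$. We take $\nu\leq1/(2N_1)$,
absorb the last term, and let $T\to\infty$.

Finally, for $p<q$ the same $c,\theta,\varepsilon,\gamma$, and hence
the same $N_1$, can be used for all nearby exponents.
\end{proof}

\section{Proof of Theorems \ref{thm:est}, \ref{thm:loc},
and \ref{thm:lin}}\label{sec:pos}

After dividing the equation by $\delta$ and rescaling $t$, we may
assume from now on that $\delta=1$ and $K=\kappa$. Take
$$
\cM=\{W:X\cdot Y\geq|X|^q,\ |Y|\leq\kappa|X|^{q-1}\}.
$$

\begin{lemma}\label{lem:adm}
Every $p\in(p_-,p_+)$ is admissible.
\end{lemma}

\begin{proof}
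Let $p\ne q$, let $\pm$ be the sign of $p-q$, and write
$\Theta=\Theta(p)$. Define $t_0>0$ and $c$ by
\begin{equation}\label{c}
t_0^2=\frac{\kappa(p-1)|p-q|}{p(p-q+1)},\qquad c=\frac{pt_0^q}{p-q}.
\end{equation}
For $W\in\cM\setminus\{0\}$ write $|X|=t_0e^y$ and $X\cdot Y=j|X|^q$,
where $j\geq1$. Set
$$
\hat X=\frac{pX}{p-1},\qquad\hat Y=\frac{pY}{c(p-q+1)}.
$$
Substituting \eqref{c} we find
\begin{equation}\label{gram}
|\hat X|^2=\frac{\kappa e^{2y}}\Theta,\qquad
|\hat Y|^2\leq\frac{\kappa e^{(2q-2)y}}\Theta,\qquad
\hat X\cdot\hat Y=\pm\frac{je^{qy}}\Theta.
\end{equation}
Condition \eqref{adm} says that $|\hat X+\hat Y|<1+je^{qy}$. The
expression $(1+je^{qy})^2\mp2je^{qy}/\Theta$ increases with $j$,
because $\Theta>1$ when $p>q$. Therefore,
\begin{multline}\label{gap}
(1+je^{qy})^2-|\hat X+\hat Y|^2\\
\geq2e^{qy}\Big(\cosh(qy)+1-
\frac{\kappa\cosh((q-2)y)\pm1}\Theta\Big).
\end{multline}
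This is positive, since $\Theta>\Gamma_\pm$.
\end{proof}

{\bf Proof of Theorem \ref{thm:est}}. We first show that, for any pair
and $p_-<s\leq p<p_+$,
\begin{equation}\label{imp}
[W]\in L_s,\quad D(W)\in L_p\quad\Longrightarrow\quad[W]\in L_p.
\end{equation}
Note that $D(W)\in L_s\cap L_p$. If $s\geq q$, then \eqref{imp} is
contained in Theorem \ref{thm:crit}. If $s<q$, let $s_*$ be the
supremum of those $s_1\in[s,\min(p,q)]$ for which $[W]\in L_{s_1}$.
Theorem \ref{thm:crit} with the exponent $s_*$ shows that
$[W]\in L_{s_*}$. Its last assertion excludes $s_*<\min(p,q)$. Thus
$[W]\in L_{\min(p,q)}$, and \eqref{imp} follows.

Now take $X=u_x$ and $Y=A(t,x,u_x)-|f|^{q-2}f$. This is a pair with
$[W]\in L_s$ and $D(W)\leq|f|$. By \eqref{imp} we may use \eqref{crit}
with $s=p$, and this gives \eqref{est}.

The dimensions could enter $N$ only through the compactness arguments
behind \eqref{sign} and \eqref{neg}. Those statements involve only
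scalar products of four vectors, namely the components of $W$ and of a
nearest point of $\cM$. Hence the constants found for $E=\bR^4$ serve
for every $E$. \qed

\medskip
{\bf Proof of Theorem \ref{thm:loc}}. It suffices to treat
$p\leq s(1+1/d)$ and then iterate. Let $Y_0=A(x,u_x)-|f|^{q-2}f$, and
let $\zeta$ be such a high power of a nonnegative cut-off function
that $\zeta^{q-1}\in C^1$. Both $\zeta^{q-1}Y_0$ and its divergence
belong to $L_{s/(q-1)}$. By the boundedness of the Riesz transforms
and the embedding theorem,
$$
g:=\Delta^{-1}G(\zeta^{q-1}Y_0)\in W^1_{s/(q-1)}\subset L_{p/(q-1)},
\qquad |u|\,|\zeta_x|\in L_p.
$$
The function $W=((\zeta u)_x,\zeta^{q-1}Y_0-g)$ is a pair with
$[W]\in L_s$. Comparing it with $\zeta\circ(u_x,A(x,u_x))\in\cM$ we
find
$$
D(W)\leq N\big(|u|\,|\zeta_x|+\zeta|f|+|g|^{1/(q-1)}\big)\in L_p.
$$
By \eqref{imp}, $(\zeta u)_x\in L_p$. \qed

\medskip
{\bf Proof of Theorem \ref{thm:lin}}. We first check that, in any
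dimension,
\begin{equation}\label{linest}
\|u_x\|_{L_p}\leq N\|f\|_{L_p}\quad\text{if }u\in C_0^\infty,\quad
u_t+(a^{ij}u_{x^i})_{x^j}=\Div f.
\end{equation}
The first interval in the theorem is $(p_-,p_+)$ for $q=2$, so there
\eqref{linest} follows from Theorem \ref{thm:est}. For symmetric $a$
we have $(a-1)(\kappa-a)\geq0$, and we may use the smaller set
$$
\{W:|Y|^2+\kappa|X|^2\leq(\kappa+1)X\cdot Y\}.
$$
For $p\ne2$ take $c=\pm\sqrt\kappa$ with the sign of $p-2$. On this
set $|cX+Y|^2\leq(\sqrt\kappa\pm1)^2X\cdot Y$, while the square of the
right-hand side of \eqref{adm} is at least
$4X\cdot Y/(\sqrt\kappa\,p|p-2|)$. Hence $p$ is admissible if
$$
(\sqrt\kappa\pm1)^2p|p-2|<4\sqrt\kappa(p-1)^2,
$$
which is equivalent to $\sqrt\kappa|p-2|<p$. Now \eqref{linest}
follows from Theorem \ref{thm:crit}.

Our assertions are the conclusions of Theorems 2.4 and 2.8 of
\cite{Kr}. Their proofs use the $VMO_x$ condition only through
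Corollary 5.4 there, which is \eqref{linest}. It is applied, with $p$
or the conjugate exponent, to matrices obtained from $a$ by
transposition, by convex combination with the identity, and by passing
to ${\rm diag}(a,1)$ in one more variable. Both our classes of
matrices are preserved by these operations, and both intervals are
preserved by conjugation. So those proofs apply unchanged. \qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:neg}

We use an infinitesimal form of the staircase laminates of \cite{AFS}
and \cite{CT}. Let $E=\bR^2$ and fix a unit vector $\omega$. By a
{\em $p$-configuration\/} we mean a number $c$, finitely many points
$W_i\in\cM\setminus\{0\}$, $i=1,...,n$, and weights $w_i\geq0$ with
sum one such that
\begin{gather}
(X_i-\omega)\cdot(Y_i-c\omega)=0\quad\text{for all }i,\label{orth}\\
\sum w_iX_i=\frac{p-1}p\,\omega,\qquad
\sum w_iY_i=\frac{p-q+1}p\,c\omega.\label{mean}
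\end{gather}

\begin{lemma}\label{lem:conf}
If a $p$-configuration exists, then \eqref{est} fails in the sense of
Theorem \ref{thm:sharp} for equation \eqref{ell} with $d=2$.
\end{lemma}

\begin{proof}
Suppose that \eqref{est} holds with a constant $N$. Identify $\bR^2$
with $\mathbb C$ and set
$$
F(W)=N^p\min_{{\rm Re}\,a\geq1,\ |a|\leq\kappa}
\big|Y-|X|^{q-2}aX\big|^{p/(q-1)}-|X|^p.
$$
This function is continuous, is negative on $\cM\setminus\{0\}$, and
satisfies $F(\lambda\circ W)=\lambda^pF(W)$. For
$u,v\in C_0^\infty(\bR^2)$ write
$W_{u,v}=(u_x,(v_{x^2},-v_{x^1}))$. Its second component is divergence
free. Choosing a minimizing $a=a(x)$ measurably and applying
\eqref{est}, we get $\int F(W_{u,v})\geq0$. So the quasiconvex
envelope
$$
\hat F(W)=\inf_{u,v\in C_0^\infty((0,1)^2)}
\int_{(0,1)^2}F(W+W_{u,v})\,dx
$$
is finite at $0$.

We use the standard fact (see \cite{KP}) that the quasiconvex envelope
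of a continuous function is either identically $-\infty$, or is
finite, rank-one convex, and locally Lipschitz. Here rank-one
directions are the $(X,Y)$ with $X\cdot Y=0$. Clearly $\hat F\leq F$,
and $\hat F$ has the same homogeneity as $F$.

Let $U_0=(\omega,c\omega)$ and, for small $h>0$,
$U_i=U_{i-1}-hw_i(W_i-U_0)$. By \eqref{orth}, $\hat F$ is convex in
the direction $W_i-U_0$. Hence
$$
(1+hw_i)\hat F(U_{i-1})\leq\hat F(U_i)+hw_i\hat F(U_{i-1}+W_i-U_0),
$$
and therefore
$$
\hat F(U_{i-1})-\hat F(U_i)\leq
hw_i\big(\hat F(W_i)-\hat F(U_0)\big)+O(h^2).
$$
By \eqref{mean}, $U_n=(1+h/p)\circ U_0+O(h^2)$, so that
$\hat F(U_n)=(1+h)\hat F(U_0)+O(h^2)$. Summing over $i$, dividing by
$h$, and letting $h\to0$ we obtain $\sum w_i\hat F(W_i)\geq0$. This
contradicts $\hat F(W_i)\leq F(W_i)<0$.
\end{proof}

\begin{lemma}\label{lem:exist}
If $p\in(r,\infty)$ equals $p_-$ or $p_+$, then a $p$-configuration
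exists.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{lem:adm}. Now $\Theta=\Gamma_\pm$.
Thus the right-hand side of \eqref{gap} is nonnegative for all $y$ and
vanishes at two opposite points $y_0,-y_0$ (counted twice if $y_0=0$).
For each of these two values of $y$ take $X,Y\in\bR^2$ with
$$
|X|=t_0e^y,\qquad X\cdot Y=|X|^q,\qquad|Y|=\kappa|X|^{q-1}.
$$
Then equality holds in \eqref{gram} and \eqref{gap}, and after a
rotation
\begin{equation}\label{dir}
\hat X+\hat Y=(1+e^{qy})\omega.
\end{equation}
Distribute the weight $1/(1+e^{qy})$ equally between $(X,Y)$ and its
mirror image in the line $\bR\omega$. The four weights add up to one.

By \eqref{gram} and \eqref{dir},
$$
\frac{\hat X\cdot\omega}{1+e^{qy}}=
\frac{\kappa e^{2y}\pm e^{qy}}{\Theta(1+e^{qy})^2}=
\frac{\kappa e^{(2-q)y}\pm1}{2\Theta(\cosh(qy)+1)}.
$$
The sum of these expressions at $y_0$ and $-y_0$ is
$\Gamma_\pm/\Theta=1$. By the mirror symmetry,
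$\sum w_i\hat X_i=\omega$. Then \eqref{dir} gives
$\sum w_i\hat Y_i=\omega$, which proves \eqref{mean}.

Condition \eqref{adm} holds on $\cM$ with $\leq$ in place of $<$.
Hence, for each of our four points, the function
$$
\psi(\lambda)=\frac{\lambda X\cdot\omega}{p-1}
+\frac{\lambda^{q-1}Y\cdot\omega}{c(p-q+1)}
-\frac{\lambda^qX\cdot Y}{c(p-q)}-\frac1p
$$
is nonpositive for $\lambda>0$. It vanishes at $\lambda=1$ by
\eqref{dir}. Consequently,
$$
0=\psi'(1)-p\psi(1)=c^{-1}(X-\omega)\cdot(Y-c\omega),
$$
which is \eqref{orth}.
\end{proof}

{\bf Proof of \eqref{CT}}. Let $\kappa=1$. For $b>0$ take
$c=-b^{q-1}$ and the two points
$$
W_1=(\omega,\omega),\qquad W_2=(-b\omega,c\omega)
$$
of $\cM$. They satisfy \eqref{orth}, and \eqref{mean} reads
$$
pw_2=\frac1{1+b},\qquad pw_1=\frac{(q-1)b^{q-1}}{1+b^{q-1}}.
$$
So they form a $p$-configuration exactly when $p=\phi(b)$. Since
$\phi<q$, Lemma \ref{lem:conf} and Theorem \ref{thm:est} show that
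$\phi\leq p_-$.

If $q=2$, then $\phi\equiv1=p_-$. If $q\ne2$, then $p_->r$. In the
configuration of Lemma \ref{lem:exist} for $p=p_-$ we have $c<0$ and
$Y=|X|^{q-2}X$. By \eqref{dir} all its vectors are parallel to
$\omega$, and by \eqref{orth} each of its points is $W_1$ or $W_2$,
with $b=|c|^{1/(q-1)}$. Thus $p_-$ is a value of $\phi$. \qed

\medskip
{\bf Proof of Theorem \ref{thm:sharp}}. A configuration for a smaller
$\kappa$ is also one for the given $\kappa$, and $\Gamma_\pm$ depend
continuously on $\kappa$. So Lemma \ref{lem:exist} provides
$p$-configurations for all finite $p\geq p_+$ and for all $p>r$ in
$[\max\phi,p_-]$. Each $p\in(r,\max\phi)$ is a value of $\phi$,
because $\phi(0+)=1$ and $\phi(\infty)=q-1$, so there we use
$W_1,W_2$. By Lemma \ref{lem:conf} the theorem holds for \eqref{ell}
with $d=2$.

For the other cases take a planar solution $u\in C_0^\infty$, with
bounded compactly supported $f$, for which
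$\|u_x\|_{L_p}/\|f\|_{L_p}$ is as large as we please. Subtracting a
distant translate, with $a$ translated accordingly, we may assume that
$\int u=0$. Then $u=\Div g$ with $g\in C_0^\infty(\bR^2)$. Set
$Y=A(x,u_x)-|f|^{q-2}f$. Extend $Y$, $f$, and $g$ by zero components
and $a$ by the identity in the remaining directions $x'$.

Let $\zeta_j=\zeta(t/j,x'/j)$ with a nonzero $\zeta\in C_0^\infty$,
$\zeta\geq0$; in the elliptic case we omit $t$. Since
$\Div(\zeta_j^{q-1}Y)=0$, the function $\zeta_ju$ solves the equation
with $f_j$ defined by
$$
|f_j|^{q-2}f_j=(\zeta_j)_t\,g+A(x,(\zeta_ju)_x)-\zeta_j^{q-1}Y.
$$
As $j\to\infty$, both $f_j-\zeta_jf$ and $(\zeta_ju)_x-\zeta_ju_x$
tend to zero uniformly. Hence
$\|(\zeta_ju)_x\|_{L_p}/\|f_j\|_{L_p}$ tends to
$\|u_x\|_{L_p}/\|f\|_{L_p}$, and no constant $N$ can serve in
\eqref{est}. \qed

\end{document}
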